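\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hgl}{\widehat{\mathfrak{gl}}}
\newcommand{\hsl}{\widehat{\mathfrak{sl}}}

\title[Characters at the critical level]{Irreducible characters of $\widehat{\mathfrak{gl}}(m|n)$ at the critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the characters of all irreducible highest weight modules over $\hgl(m|n)$ at the critical level, with no assumption of integrability, integrality or typicality. For any symmetrisable affine Lie superalgebra we attach to each linkage class of critical weights a matrix of Kazhdan--Lusztig type, built from an explicit oriented graph. We prove that it gives all irreducible characters of the class up to one common power series in $e^{-\delta}$. In type $A$ we find this series.
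\end{abstract}

\maketitle

\section{Introduction}

Let $\mathfrak g$ be an affine Lie superalgebra with null root $\delta$. We write $M(\lambda)$ and $L(\lambda)$ for the Verma module and the irreducible module of highest weight $\lambda-\rho$. The weight $\lambda$ is \emph{critical} if $(\lambda,\delta)=0$. The Casimir operator then has the same eigenvalue on all the modules $M(\lambda-k\delta)$, and every imaginary root produces singular vectors. The character of $L(\lambda)$ for generic critical $\lambda$ was conjectured by Kac and Kazhdan \cite{KK}. For Lie algebras there are several proofs (see \cite{Fr}), and the super case is due to Gorelik \cite{Go}.

For special critical weights of affine Lie algebras there are the formulas of Arakawa \cite{Ar2} and Frenkel--Gaitsgory \cite{FG} in the dominant case and of Arakawa--Fiebig \cite{AF} in the subgeneric case. The last paper also discusses the general conjecture of Feigin, Frenkel and Lusztig. For superalgebras much less is known. The problem for $\mathfrak{gl}(m|n)$ itself is solved \cite{Br,CLW}, but the affine formulas \cite{KW,GK2} mostly concern modules with some integrability and non-critical level. We know of no formula for general critical weights, even for $\hsl(2|1)$. This algebra already shows a new effect. Put $x=e^{-\delta}$ and
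$$
\varphi=\prod_{k\ge1}(1-x^k),\qquad \Theta(y)=\prod_{k\ge1}(1+yx^{k-1})(1+y^{-1}x^k).
$$
For generic critical $\lambda$ the ratio $\ch L(\lambda)/\ch M(\lambda)$ is $\varphi^2$. If $\lambda$ is generic among the critical weights orthogonal to an odd positive root $\beta$ of $\mathfrak{sl}(2|1)$, the ratio is $\varphi/\Theta(e^{-\beta})$. So one power of $\varphi$ is lost, and the imaginary roots cannot be treated independently of the real ones.

In this paper we solve the problem for $\hgl(m|n)$ and all critical weights. For any symmetrisable affine $\mathfrak g$, twisted or not, and any linkage class $E$ of critical weights we prove that
$$
\ch L(\lambda)=g_E(x)\sum_{\mu\in E}P_{\lambda\mu}(1)\,\ch M(\mu),\qquad \lambda\in E .
$$
The polynomials $P_{\lambda\mu}(v)$ are given by a combinatorial recursion, and the series $g_E$ is the same for the whole class (Theorem \ref{relative}). In type $A$ we determine $g_E$ (Theorem \ref{main}). For the other types we determine it only when one character in the class is already known.

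Our argument has some resemblance to the treatment of Jack--Laurent symmetric functions by Sergeev and Veselov \cite{SV}. At special values of their parameter several eigenvalues collide. They leave the parameter free and use translation operators, which multiply by a fixed function and then project, and which stay regular at the special value. With these they reach every member of a class from one member for which the answer is classical, each step contributing a zero or a pole of known order. We treat collisions of the Casimir eigenvalues geometrically. We multiply a master function by a power of a monomial, and the role of the projector is played by an exact functor due to Deligne \cite{Ka} (see also \cite{GL}). Regularity forces each real root to contribute a single monomial $v^w$, and these monomials carry the answer from one weight to its whole class.

The link between local systems and highest weight modules comes from \cite{ScV,BFS,KV}. The use of weights and duality goes back to \cite{KL}, and for these local systems it appears in the theory of multiple Dirichlet series (see \cite{SW}). The ordered product below is modelled on Dyer's formula for $R$-polynomials \cite{Dy} and on Reineke's recursion \cite{Re}.

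Section 2 introduces the classes and the polynomials $P_{\lambda\mu}$. Section 3 expresses the characters through intersection cohomology. In Section 4 we construct the translation and prove the formula above. In Section 5 we find $g_E$ in type $A$, using free fields and a theorem of Arakawa.

\section{Equivalence classes and transition matrices}

Let $\mathfrak g$ be a complex contragredient Lie superalgebra with linearly independent simple roots $\alpha_i$ and symmetric Cartan matrix $((\alpha_i,\alpha_j))$. Let $Q$ be the root lattice and $Q_+$ its positive cone, and write $\mu\le\lambda$ if $\lambda-\mu\in Q_+$. As usual $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$.

We assume that $\mathfrak g$ is affine \cite{vL}, and use only the following consequence. There is a primitive $\delta\in Q_+$ orthogonal to $Q$ such that all roots outside $\mathbb Z\delta$ have multiplicity one. Moreover, if a ray not passing through $\delta$ contains roots, they are either one even non-isotropic root, or an odd non-isotropic root and its double, or one odd isotropic root.

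For $0\ne\nu\in Q_+$ put
$$
\omega_\lambda(\nu)=(\lambda,\lambda)-(\lambda-\nu,\lambda-\nu),\qquad
a(\nu)=\sum_{k\gamma=\nu}(-1)^{(k-1)|\gamma|}\dim\mathfrak g_\gamma ,
$$
where $k\ge1$ and $\gamma$ is a positive root of parity $|\gamma|$. If $\nu\notin\mathbb Z\delta$, then $a(\nu)\in\{0,1\}$ for non-isotropic $\nu$, while $a(k\beta)=(-1)^{k-1}$ for an odd isotropic root $\beta$. Up to a constant, the Shapovalov determinant in degree $\nu$ is \cite{KK,GK1}
\begin{equation}\label{det}
\prod_{0<\gamma\le\nu}\omega_\lambda(\gamma)^{\,a(\gamma)\dim U(\mathfrak n_+)_{\nu-\gamma}} .
\end{equation}
Hence the Jantzen filtration, whose term $M^1(\lambda)$ is the maximal submodule, satisfies
\begin{equation}\label{sum}
\sum_{j\ge1}\ch M^j(\lambda)=\sum_{\omega_\lambda(\gamma)=0}a(\gamma)\ch M(\lambda-\gamma).
\end{equation}

We draw an \emph{arrow} $\lambda\to\mu$ if $\nu=\lambda-\mu$ lies in $Q_+\setminus\mathbb Z\delta$, $\omega_\lambda(\nu)=0$ and $a(\nu)\neq0$. Its sign is $a_{\lambda\mu}=a(\nu)=\pm1$. A \emph{class} is an equivalence class of critical weights for the relation generated by the arrows and by $\lambda\sim\lambda-\delta$.

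Fix real numbers $\theta(\alpha_i)$, linearly independent over $\mathbb Q$, and extend $\theta$ linearly. The \emph{slope} of $\nu>0$ is $\sigma(\nu)=\theta(\nu)/\operatorname{ht}\nu$. Two vectors have the same slope only if they lie on the same ray. The \emph{exponent} of an arrow is the signed number of triangles over it:
\begin{equation}\label{w}
w_{\lambda\mu}=a_{\lambda\mu}\sum_{\lambda\to\kappa\to\mu}\pm\, a_{\lambda\kappa}a_{\kappa\mu},
\end{equation}
with the minus sign exactly when $\sigma(\lambda-\kappa)<\sigma(\kappa-\mu)$.

Fix a class $E$. Let $\mathcal U$ be the group of matrices $(X_{\lambda\mu})_{\lambda,\mu\in E}$ over $\mathbb Q[v^{\pm1}]$ such that $X_{\lambda\lambda}=1$, $X_{\lambda\mu}=0$ unless $\mu\le\lambda$, and $X_{\lambda-\delta,\mu-\delta}=X_{\lambda\mu}$. The bar denotes the substitution $v\mapsto v^{-1}$. For a ray $\ell$ let $\mathcal U_\ell$ be the subgroup of matrices supported on $\lambda-\mu\in\ell$. By induction on height, every element of $\mathcal U$ is uniquely a product of elements of the $\mathcal U_\ell$, with slopes increasing from left to right. Grouping the slopes below, equal to and above $\sigma(\delta)$ gives the Gauss decomposition $\mathcal U=\mathcal U_-\mathcal U_\delta\,\mathcal U_+$.

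If we choose representatives of $E$ modulo $\mathbb Z\delta$, the entries become Laurent series in $x$. Then $\mathcal U_\delta$ consists of the diagonal matrices with entries $D_\lambda\in1+x\,\mathbb Q[v^{\pm1}][[x]]$, and it normalises $\mathcal U_\pm$.

For each ray $\ell$ not containing $\delta$ define $S_\ell\in\mathcal U_\ell$ by
\begin{equation}\label{S}
(S_\ell)_{\lambda\mu}=a_{\lambda\mu}\,v^{w_{\lambda\mu}}(v-v^{-1})\quad\text{if }\lambda\to\mu,\ \lambda-\mu\in\ell,
\end{equation}
the other off-diagonal entries being zero. Let $S_\pm\in\mathcal U_\pm$ be the ordered products of the $S_\ell$. We call $D\in\mathcal U_\delta$ \emph{balancing} if
$$
R=S_-DS_+\quad\text{satisfies}\quad R\bar R=1 .
$$
The existence of a balancing matrix is part of Theorem \ref{factor}.

\begin{proposition}\label{unique}
A balancing matrix is unique up to a scalar series $c$ with $c\bar c=1$. It can be read off from the Gauss decomposition $\bar S_+S_-=G_-G_0G_+$ by the formulas
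\begin{equation}\label{gauss}
G_-=\bar D^{-1}\bar S_-^{-1}\bar D,\qquad G_0=(D\bar D)^{-1},\qquad G_+=DS_+^{-1}D^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
The equation $R=\bar R^{-1}$ is equivalent to $\bar S_+S_-=\bar D^{-1}\bar S_-^{-1}S_+^{-1}D^{-1}$, and hence to (\ref{gauss}). Conjugation by $D$ multiplies the $(\lambda,\mu)$ entry by $D_\lambda/D_\mu$. If $\lambda\to\mu$, then the corresponding entry of $S_+^{-1}$ or of $S_-^{-1}$ is congruent to $-a_{\lambda\mu}(v-v^{-1})$ modulo $(v-1)^2$, so it is non-zero. Therefore (\ref{gauss}) determines $D_\lambda/D_\mu$ along every arrow, and so determines $D$ up to a scalar. The middle formula gives the condition on the scalar.
\end{proof}

One may fix the scalar by taking $D_\lambda=(G_0)_\lambda^{-1/2}$ at one chosen weight. Given $R$, the usual triangular recursion produces a unique $P\in\mathcal U$ with
\begin{equation}\label{P}
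\bar P=PR,\qquad P_{\lambda\mu}\in v\,\mathbb Q[v]\quad(\lambda\ne\mu).
\end{equation}
Every $P_{\lambda\mu}$ is found in finitely many steps.

\begin{corollary}\label{scalar}
The matrix $P$ is unique up to a scalar series in $x$.
\end{corollary}

\begin{proof}
Write $c=\bar g/g$ with $g\in1+vx\,\mathbb Q[v][[x]]$. Then $gP$ solves (\ref{P}) for $cR$.
\end{proof}

For example, let $\mathfrak g=\hsl(2)$, $(\lambda,\alpha^\vee)=1$ and $\sigma(\alpha)<\sigma(\delta)$. The representatives are $\lambda$ and $\lambda-\alpha$, all the exponents vanish, and we can take
$$
D=\operatorname{diag}\Big(\frac{1-v^{-2}x}{1-x},\ \frac{1-x}{1-v^2x}\Big),\qquad
P=\begin{pmatrix}1&-v\\-vx&1\end{pmatrix}.
$$
Theorem \ref{main} gives $g_E=\varphi/(1-x)$, which agrees with \cite{Ar2,AF}.

\section{Local systems and characters}

In this section the weights need not be critical. For $\mu\le\lambda$ write $\nu=\lambda-\mu=\gamma_1+\dots+\gamma_N$ as a sum of simple roots. We call $\gamma_j$ the colour of the coordinate $z_j$, and denote by $G$ the group of permutations preserving the colours. The master function
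$$
\Phi_{\lambda\mu}=\prod_j z_j^{-(\lambda-\rho,\gamma_j)}\prod_{j<k}(z_j-z_k)^{(\gamma_j,\gamma_k)}
$$
is homogeneous of degree $-\omega_\lambda(\nu)/2$. For small $\h<br>bar\neq0$ the connection $d+\hbar\,d\log\Phi_{\lambda\mu}$ defines a local system outside the hyperplanes $z_j=0$ and $z_j=z_k$. We multiply the natural action of $G$ on it by the sign of the induced permutation of the even coordinates. Let $\mathcal I_{\lambda\mu}$ be its intermediate extension to $\mathbb C^N$, shifted to be perverse.

\emph{All functors are derived, and all cohomology spaces are replaced by their $G$-invariant parts.} By homogeneity the stalk $H_{\lambda\mu}$ of $\mathcal I_{\lambda\mu}$ at the origin equals $H^*(\mathbb C^N,\mathcal I_{\lambda\mu})$. If $\omega_\lambda(\nu)\ne0$ it vanishes, because rescaling has non-trivial monodromy. Put
$$
\mathbf P_{\lambda\mu}=\sum_k(-v)^k\dim H^{-k}_{\lambda\mu}.
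$$
Then $\mathbf P_{\lambda\lambda}=1$, and $\mathbf P_{\lambda\mu}\in v\,\mathbb Z[v]$ for $\mu<\lambda$ by the support condition.

We need a theorem of Khoroshkin and Varchenko \cite[Sections 5, 6]{KV}. To each flat $X$ of a central arrangement with exponents one attaches the flag space $F_X$ with a symmetric bilinear form \cite{ScV}. Both depend only on the hyperplanes containing $X$, and they are multiplicative for products of arrangements. Let $\bar F_X$ be the quotient of $F_X$ by the kernel of the form. \emph{If the exponents are close to zero, the cohomology of the intermediate extension is computed by the complex of flag forms $\bigoplus_X\bar F_X$, with $\bar F_X$ in degree $-\dim X$. This is compatible with finite symmetry groups.} Changing $\hbar$ only rescales this complex, so $\mathbf P$ does not depend on $\hbar$.

\begin{proposition}\label{char}
For every $\lambda$ we have $\ch L(\lambda)=\sum_\mu\mathbf P_{\lambda\mu}(1)\ch M(\mu)$.
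\end{proposition}

\begin{proof}
We adapt the calculation of \cite{ScV} to odd generators. The space $F_{\{0\}}$ has a basis of flags $F_\pi$, in which the coordinates are set to zero one at a time in the order $\pi$. The pairing of two flags is a signed sum of products of exponents over the sets of $N$ hyperplanes generating both. For $F_\pi$ and $F_{\pi'}$ such a set is obtained by choosing, for each $j$, either $z_j=0$ or $z_j=z_k$ with $k$ preceding $j$ in both orders. Writing $k\prec j$ for this, we find that the pairing is
$$
(-\hbar)^N\operatorname{sgn}\pi\,\operatorname{sgn}\pi'\,\prod_j\Big(\lambda-\rho-\sum_{k\prec j}\gamma_k,\ \gamma_j\Big).
$$
Multiply $F_\pi$ by the sign of the order induced on the even coordinates. Then $G$ permutes the basis freely, and the orbits correspond to the words of degree $\nu$ in the Chevalley generators. Up to non-zero factors in rows and columns, the pairing of two orbit sums is the sum of the displayed products over all colour-preserving matchings of the two words. Each is taken with the sign of the permutation of the odd letters. The same sum arises when a word in the $e_i$ is applied to a word in the $f_i$ acting on the highest vector. Hence $\dim\bar F_{\{0\}}^G=\dim L(\lambda)_{\mu-\rho}$.

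Now group the flats by the set $J$ of coordinates vanishing on them. The hyperplanes through such a flat form a product of the full arrangement in $z_J$ and an arrangement of diagonals, whose exponents do not involve $\lambda$. Taking the Euler characteristic gives
$$
\sum_\mu\mathbf P_{\lambda\mu}(1)e^{\mu-\rho}=d\cdot\ch L(\lambda)
$$
with a series $d$ independent of $\lambda$. For generic $\lambda$ the left side is $e^{\lambda-\rho}$ and $L(\lambda)=M(\lambda)$. Thus $d=1/\ch U(\mathfrak n_-)$.
\end{proof}

Let $J\subset\{1,\dots,N\}$ and $\kappa=\lambda-\sum_{j\in J}\gamma_j$. Up to a constant,
$$
\Phi_{\lambda\mu}=\Phi_{\lambda\kappa}(z_J)\,\Phi_{\kappa\mu}(z_{J^c})\prod_{j\in J,\,k\notin J}(1-z_j/z_k)^{(\gamma_j,\gamma_k)} .
$$
Therefore, on the open set where $z_k\ne0$ and $z_k\ne z_j$ for $j\in J$, $k\notin J$,
\begin{equation}\label{fact}
\mathcal I_{\lambda\mu}=(\mathcal I_{\lambda\kappa}\boxtimes\mathcal I_{\kappa\mu})\otimes\mathcal E ,
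\end{equation}
where $\mathcal E$ is a rank one local system, equivariantly trivial along $z_J=0$.

Put $U=(\mathbb C^*)^N$ and $T=U/\mathbb C^*$. If $\nu>0$ and $\omega_\lambda(\nu)=0$, then $\mathcal I_{\lambda\mu}|_U$ is the shifted pull-back of a perverse sheaf $\mathcal F$ on $T$. The class of $d\log(z_1\cdots z_N)$ is $G$-invariant, so
\begin{equation}\label{UT}
H_c^*(U,\mathcal I_{\lambda\mu})=H^*_c(\mathbb C^*)[1]\otimes H_c^*(T,\mathcal F).
\end{equation}
We compute this space at a general point of the wall $\omega_\lambda(\nu)=0$.

\begin{lemma}\label{generic}
Let $\nu\notin\mathbb Z\delta$ and $\omega_\lambda(\nu)=0$. Suppose that $\omega_\lambda(\gamma)\ne0$ for all $0<\gamma<\nu$ not proportional to $\nu$. Then $H_c^*(T,\mathcal F)$ has dimension $|a(\nu)|$ and Euler characteristic $a(\nu)$.
\end{lemma}

\begin{proof}
Consider the composition factors $L(\kappa)$ of $M^1(\lambda)$ with $\kappa\ge\mu$. If no arrow from $\lambda$ ends in this range, there are none by (\ref{sum}). Otherwise we claim that there is exactly one, the end of the shortest arrow. For non-isotropic $\nu$ this is immediate, as only $\gamma=\nu$ contributes to (\ref{sum}). In the remaining case the ray contains an odd isotropic root $\beta$, and the hypothesis also holds for $\lambda-\beta$ in place of $\lambda$. The multiplicity of $L(\lambda-\beta)$ in the right side of (\ref{sum}) is $1$. By induction, that of $L(\lambda-k\beta)$ with $k\ge2$ is $(-1)^{k-1}+(-1)^{k-2}=0$. This proves the claim.

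For $\mu\le\kappa\le\lambda$, the invariant direct image of $\mathcal I_{\kappa\mu}$ gives a simple perverse sheaf $I_\kappa$ on $\mathbb C^N/G$, the remaining coordinates being set to zero. Let $J_\kappa$ be the extension by zero of its restriction to the locus where no further coordinate vanishes. This locus is the complement of a divisor, so $J_\kappa$ is perverse. By (\ref{fact}) we have $[I_\kappa]=\sum\mathbf P_{\kappa\kappa'}(1)[J_{\kappa'}]$ in the Grothendieck group. Proposition \ref{char} then shows that $[J_\lambda:I_\kappa]=[M(\lambda):L(\kappa)]$. So either $J_\lambda=I_\lambda$, or there is an exact sequence
$$
0\to I_\kappa\to J_\lambda\to I_\lambda\to0
$$
with $\kappa$ as in the claim.

The stalk of $J_\lambda$ at the origin is zero. Hence $H_{\lambda\mu}=0$ or $H_{\lambda\mu}=H_{\kappa\mu}[1]$ respectively. By induction $H_{\lambda\mu}=0$ if $a(\nu)=0$. Otherwise it is one-dimensional in degree $-k$, where $k=1$ for non-isotropic $\nu$ and $\nu=k\beta$ for isotropic $\nu$.

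Verdier duality replaces $\hbar$ by $-\hbar$. So the spaces $H_c^*(I_\kappa)$ and $H_c^*(I_\lambda)$ vanish if $a(\nu)=0$, and otherwise they are one-dimensional in degrees $k-1$ and $k$. The connecting map is zero for degree reasons. Since $H_c^*(J_\lambda)$ is the space (\ref{UT}), we see that $H^*_c(T,\mathcal F)$ is zero or one-dimensional in degree $k-1$.
\end{proof}

\section{Translation along the walls}

Let $\nu=\lambda-\mu>0$ and $\omega_\lambda(\nu)=0$. Choose a weight $\xi$, integral on $Q$, such that $(\xi,\gamma)$ has the same sign as $\sigma(\nu)-\sigma(\gamma)$ for all $0<\gamma\le\nu$. Such a $\xi$ exists by rational approximation in the hyperplane $(\xi,\nu)=0$. The monomial $f=\prod z_j^{(\xi,\gamma_j)}$ is a $G$-invariant function on $T$. Multiplying $\Phi_{\lambda\mu}$ by $f^{-t}$ translates $\lambda$ and $\mu$ by $t\xi$ and keeps them on the wall. The space $H_c^*(T,\mathcal F)$ can jump at special $t$, so we replace it by
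$$
\Omega_{\lambda\mu}=H_c^*(\mathbb C,\,j_*f_!\mathcal F),\qquad j:\mathbb C^*\hookrightarrow\mathbb C .
$$
The next statement is analogous to the regularity of translation operators in \cite[Proposition 3.1]{SV}.

\begin{proposition}\label{regular}
The graded dimension of $\Omega_{\lambda+t\xi,\mu+t\xi}$ does not depend on $t$, and the Euler characteristic of $\Omega_{\lambda\mu}$ depends only on $\nu$. If $\nu\notin\mathbb Z\delta$, then $\Omega_{\lambda\mu}$ has dimension $|a(\nu)|$ and Euler characteristic $a(\nu)$.
\end{proposition}

\begin{proof}
We recall Deligne's argument \cite{Ka}. Let $K$ be perverse on $\mathbb C^*$. By Artin's theorem $H_c^*(\mathbb C,j_*K)$ lies in degrees $\ge0$. It is also the ordinary cohomology of the extension of $K$ by zero to $\mathbb P^1\setminus\{0\}$, so it lies in degrees $\le0$. Its dimension is therefore $\chi(\mathbb C^*,K)$. Thus $\dim\Omega^i_{\lambda\mu}$ is the Euler characteristic of the $i$-th perverse cohomology of $(f_!\mathcal F)^G$. Translation tensors this sheaf with a rank one local system, which does not change the Euler characteristic.

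In particular $\chi(\Omega_{\lambda\mu})=\chi(H_c^*(T,\mathcal F))$. The last number is unchanged by translation along any integral vector orthogonal to $\nu$, for the same reason. So it is constant on the wall.

For generic small $t$ the monodromy of $f_!\mathcal F$ at $0$ has no eigenvalue $1$, and then $\Omega=H_c^*(T,\mathcal F)$. For such $t$ the weight $\lambda+t\xi$ satisfies the hypothesis of Lemma \ref{generic}, which gives the last claim.
\end{proof}

We now introduce weights in the sense of Hodge theory. Fix the finite interval $[\mu,\lambda]$. Consider the smallest subspace defined over $\mathbb Q$ containing the vector with coordinates $(\alpha_i,\alpha_j)$ and $(\lambda-\rho,\alpha_i)$. Any of its points can be used in place of $\hbar$ times this vector. The resulting local systems satisfy (\ref{fact}) and are parametrised by an algebraic torus $Z$, in which the original line is Zariski dense.

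The graded dimensions of the spaces $H_{\kappa\kappa'}$ and $\Omega_{\kappa\kappa'}$ for this interval are constant on a dense open set $Z^\circ\subset Z$. Indeed, they arise from the tautological local system over $\mathbb C[Z]$ by finitely many direct images, restrictions and truncations. At each step the stalks of the cohomology sheaves form finitely many finitely generated modules. After shrinking $Z$ these are free, and the operations commute with specialisation. We may also assume that $Z^\circ$ is stable under inversion, and that on it rescaling has non-trivial monodromy whenever $(\kappa,\kappa)\ne(\kappa',\kappa')$.

The set $Z^\circ$ contains our local systems for all small $\hbar\ne0$. It also contains torsion points, and we pass to one of them. The local systems then have finite order, so $\mathcal I$ and $\mathcal F$ underlie pure Hodge modules with cyclotomic coefficients \cite{Sa}. We shift the weights so that they have weight zero, and put
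$$
[H]=\sum_{i,w}(-1)^i\,v^{-w}\dim\operatorname{gr}^W_wH^i .
$$

The space $H^i_{\lambda\mu}$ has weights $\le i$ as a stalk and weights $\ge i$ as global cohomology. Hence $\mathbf P_{\lambda\mu}=[H_{\lambda\mu}]$, and by duality $\bar{\mathbf P}_{\lambda\mu}=[H_c^*(\mathbb C^N,\mathcal I_{\lambda\mu})]$. Stratify $\mathbb C^N$ by the set of vanishing coordinates and apply (\ref{fact}). This shows that the matrix $\mathbf R=\mathbf P^{-1}\bar{\mathbf P}$ has entries
\begin{equation}\label{R}
\mathbf R_{\lambda\mu}=[H_c^*(U,\mathcal I_{\lambda\mu})] .
\end{equation}
In particular $\mathbf R_{\lambda\mu}=0$ if $\omega_\lambda(\nu)\neq0$. Note that $\mathbf R$ is defined on the whole coset $\lambda+Q$, does not depend on our choices, and satisfies $\mathbf R\bar{\mathbf R}=1$. Factor it as $\prod\mathbf S_\ell$ by increasing slopes, and let $\mathbf S_{\lambda\mu}$ be the entry of the factor with $\nu\in\ell$.

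\begin{proposition}\label{entry}
If $\omega_\lambda(\nu)=0$, then $\mathbf S_{\lambda\mu}=(v-v^{-1})[\Omega_{\lambda\mu}]$. Otherwise $\mathbf S_{\lambda\mu}=0$.
\end{proposition}

\begin{proof}
Write $\mathbf R=R_<\mathbf S_\ell R_>$, and let $B$ be the set of $\kappa<\lambda$ with $\sigma(\lambda-\kappa)<\sigma(\nu)$. The row $y$ of $R_<^{-1}$ with index $\lambda$ is supported on $B\cup\{\lambda\}$. The row $y\mathbf R$ vanishes on $B$ and has the entry $\mathbf S_{\lambda\mu}$ at $\mu$. Solving for $y$ we get Reineke's formula \cite{Re}
\begin{equation}\label{reineke}
\mathbf S_{\lambda\mu}=\sum(-1)^{l-1}\,\mathbf R_{\kappa_0\kappa_1}\cdots\mathbf R_{\kappa_{l-1}\kappa_l},
\end{equation}
summed over the chains $\lambda=\kappa_0>\dots>\kappa_l=\mu$ with $\kappa_1,\dots,\kappa_{l-1}\in B$. This proves the second claim.

Now let $\omega_\lambda(\nu)=0$. Consider the braid fan of $T$. Its rays correspond to the proper non-empty sets $J$ of coordinates tending to zero, and its cones $C$ to the chains $J_1\subset\dots\subset J_{l-1}$. The $G$-orbits of cones thus correspond to all chains $\kappa_0>\dots>\kappa_l$. Call a ray \emph{positive} if $f$ has positive order along it. The chains in (\ref{reineke}) are those whose cones have only positive rays.

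Let $\mathcal F_C$ be the perverse sheaf on $T$ obtained from $\boxtimes_i\,\mathcal I_{\kappa_{i-1}\kappa_i}$. By (\ref{R}),
\begin{equation}\label{prod}
(v-v^{-1})[H_c^*(T,\mathcal F_C)]=\mathbf R_{\kappa_0\kappa_1}\cdots\mathbf R_{\kappa_{l-1}\kappa_l}.
\end{equation}
Here the invariants are taken for the stabiliser of $C$, which fixes $C$ pointwise.

Choose a regular $G$-invariant refinement of the fan on whose cones the order of $f$ does not change sign. It is enough to refine a fundamental chamber of the reflection group $G$ and reflect. On the corresponding toric variety $Y$ the function $f$ extends to a map $Y\to\mathbb P^1$.

Let $\tau$ be a new cone whose relative interior lies in that of $C$, with orbit $O_\tau=T/T_\tau$. The ratios $z_j/z_k$ with $j\in J_i$, $k\notin J_i$ are regular near $O_\tau$ and vanish on it. By (\ref{fact}), near $O_\tau$ the sheaves $\mathcal F$ and $\mathcal F_C$ differ by a local system which extends over $O_\tau$ and is trivial there. Also $\mathcal F_C$ is locally constant along the orbits of $T_\tau$. So locally $\mathcal F$ is an external product of a sheaf on $O_\tau$ with rank one local systems on punctured discs.

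We can therefore extend $\mathcal F$ by the direct image across the positive divisors and by zero across the others, in any order. Call the result $\tilde{\mathcal F}$. Since $Y\to\mathbb P^1$ is proper, $\Omega_{\lambda\mu}=H^*(Y,\tilde{\mathcal F})$.

The restriction of $\tilde{\mathcal F}$ to $O_\tau$ vanishes unless all rays of $\tau$ are positive. In that case it is $\pi_*\mathcal F_C$, where $\pi:T\to O_\tau$ is the projection. If the monodromy along $T_\tau$ is non-trivial, both $\pi_*\mathcal F_C$ and $\pi_!\mathcal F_C$ vanish. Otherwise they are compared by $[H^*(T_\tau)]=(-1)^{\dim\tau}[H^*_c(T_\tau)]$. In both cases $O_\tau$ contributes $(-1)^{\dim\tau}[H_c^*(T,\mathcal F_C)]$. Hence
$$
[\Omega_{\lambda\mu}]=\sum_{C\bmod G}e(C)\,[H_c^*(T,\mathcal F_C)],\qquad e(C)=\sum_\tau(-1)^{\dim\tau},
$$
where $\tau$ has only positive rays and its relative interior lies in that of $C$.

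If $C$ has no positive ray, the sum of $e(C')$ over all faces $C'$ of $C$ is $1$, coming from the zero cone. Otherwise this sum is $0$. Indeed, in the triangulated cross-section of $C$ the subcomplex spanned by the positive vertices is a deformation retract of the non-empty convex set where the order of $f$ is positive. By M\"obius inversion, $e(C)=(-1)^{\dim C}$ if all rays of $C$ are positive, and $e(C)=0$ otherwise. It remains to compare (\ref{prod}) with (\ref{reineke}).
\end{proof}

\begin{thm}\label{factor}
For critical $\lambda$ the entries $\mathbf R_{\lambda\mu}$ and $\mathbf P_{\lambda\mu}$ vanish unless $\mu$ is in the class of $\lambda$. On each class $\mathbf R=S_-DS_+$ with a balancing matrix $D$.
\end{thm}

\begin{proof}
Let $\nu\notin\mathbb Z\delta$. By Propositions \ref{regular} and \ref{entry}, $\mathbf S_{\lambda\mu}=0$ unless $\lambda\to\mu$. For an arrow $\Omega_{\lambda\mu}$ is one-dimensional, so $\mathbf S_{\lambda\mu}=a_{\lambda\mu}v^w(v-v^{-1})$ for some integer $w$. Thus $\mathbf R$ preserves the classes, and by the recursion (\ref{P}) so does $\mathbf P$. Both matrices are invariant under the shift by $\delta$, because the master function is.

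To find $w$ put $v=e^\epsilon$ and write $\mathbf S_\ell=1+2\epsilon A_\ell+2\epsilon^2W_\ell+O(\epsilon^3)$. On an arrow the entries of $A_\ell$ and $W_\ell$ are $a_{\lambda\mu}$ and $a_{\lambda\mu}w$. The terms of order $\epsilon^2$ in $\mathbf R\bar{\mathbf R}=1$ give
$$
\sum_\ell W_\ell=\sum_\ell A_\ell^2-\sum_{\sigma(\ell)<\sigma(\ell')}(A_\ell A_{\ell'}-A_{\ell'}A_\ell).
$$
For the ray of $\delta$ the matrix $A_\ell$ is a scalar series in $x$, by Proposition \ref{regular}. So it drops out of the commutators, and its square has no entries on arrows. What is left is $w=w_{\lambda\mu}$. Hence $\mathbf S_\ell=S_\ell$ for all the other rays, and the factor at $\delta$ is balancing.
\end{proof}

\begin{thm}\label{relative}
Let $E$ be a class of critical weights of a symmetrisable affine Lie superalgebra, and let $P$ be defined by (\ref{w})--(\ref{P}). There is a series $g_E\in1+x\,\mathbb Q[[x]]$ such that
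\begin{equation}\label{formula}
\ch L(\lambda)=g_E(x)\sum_{\mu\in E}P_{\lambda\mu}(1)\ch M(\mu)\qquad\text{for all }\lambda\in E .
\end{equation}
\end{thm}

\begin{proof}
By Theorem \ref{factor} and Corollary \ref{scalar}, the matrices $\mathbf P$ and $P$ differ by a scalar series. Put $v=1$ and apply Proposition \ref{char}.
\end{proof}

\begin{corollary}\label{trivial}
One irreducible character determines all the others in its class. In particular, if $(\rho,\delta)=0$, as for $\mathfrak{osp}(2n+2|2n)^{(1)}$ and $D(2,1;a)^{(1)}$, then (\ref{formula}) and $\ch L(\rho)=1$ give all the characters in the class of the trivial module.
\end{corollary}

\section{The common factor in type $A$}

Let $V=\mathbb C^{m|n}$ have a homogeneous basis taken in any order, with $s_i=1$ for the even vectors and $s_i=-1$ for the odd ones. Then $(\varepsilon_i,\varepsilon_j)=s_i\delta_{ij}$. The positive real roots are $\varepsilon_i-\varepsilon_j+l\delta$, $i\ne j$, with $l>0$ or with $l=0$, $i<j$. We consider $\hgl(V)$ at the levels
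\begin{equation}\label{level}
\eta(X,Y)=k\str(XY)-\tfrac12\str(\ad X\ad Y).
\end{equation}
The critical level is $k=0$. At this level put
$$
N_V(\lambda)=\ch L(\lambda)/\ch M(\lambda).
$$
This series depends only on the differences of the coordinates $\lambda_i=(\lambda,\varepsilon_i)$.

Until Corollary \ref{nn} we assume that $m\ne n$ and $m+n\ge2$. Then $\hsl(m|n)$ is one of the algebras of Section 2, and $\hgl(m|n)$ differs from it by a Heisenberg algebra of level proportional to $k$. Hence $N_V$ is $\varphi$ times the corresponding ratio for $\hsl(m|n)$, and the Shapovalov determinant is (\ref{det}) times a power of $k$.

\begin{proposition}\label{levi}
Let $V=\bigoplus V_j$ be a decomposition into coordinate subspaces and $\nu\in Q_+$. Let $\lambda$ be critical. Suppose that $\omega_\lambda(\gamma)\neq0$ whenever $0<\gamma\le\nu$ and $\gamma$ is a multiple of a real root joining two different $V_j$. Then $N_V(\lambda)$ and $\prod_jN_{V_j}(\lambda|_{V_j})$ have the same coefficients at $e^{-\nu'}$ for all $\nu'\le\nu$.
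\end{proposition}

\begin{proof}
We use Wakimoto modules \cite{Wa,Fr}, splitting one space at a time. Let $\mathfrak a$ be a direct sum of general linear superalgebras, and split one of the underlying spaces as $V'\oplus V''$. This defines a grading $\mathfrak a=\mathfrak a_{-1}\oplus\mathfrak a_0\oplus\mathfrak a_1$ with $\mathfrak a_1=\operatorname{Hom}(V'',V')$.

Take free fields $b_u(z)$, $u\in\mathfrak a_1$, and an $\mathfrak a_1$-valued field $q(z)$ with $b_u(z)q(w)\sim u/(z-w)$. Take also currents $J$ for $\mathfrak a_0$ of level $\eta+\str_{\mathfrak a_1}(\ad\cdot\,\ad\cdot)$, which is (\ref{level}) for $\mathfrak a_0$ with the same $k$. Koszul signs are understood. For $X\in\mathfrak a$ put $X^z=e^{\ad q(z)}X$ and
$$
X(z)=\ :\!b_{X^z_1}(z)\!:+\,J_{X^z_0}(z)+\eta(\partial q(z),X).
$$
These fields are currents of level $\eta$. Indeed, the derivative of $X^z$ with respect to $q$ in the direction $u$ is $[u,X^z]$. So in $X(z)Y(w)$ the simple contractions of the first two terms give the first two terms of $[X,Y](w)/(z-w)$. The double contraction cancels the shift of the level. The remaining terms add up to
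$$
\frac{\eta(X^z,Y^w)}{(z-w)^2}\sim\frac{\eta(X,Y)}{(z-w)^2}+\frac{\eta(\partial q(w),[X,Y])}{z-w},
$$
as required.

Take the Fock module for $b,q$ in which the creation operators are the modes of negative weight. Tensoring with it is an exact functor $W$ from highest weight $\hat{\mathfrak a}_0$-modules and their duals to $\hat{\mathfrak a}$-modules. It takes characters of Verma modules to characters of Verma modules. The vacuum has weight $\sum(-1)^{|\alpha|}\alpha$, summed over the negative roots of $\mathfrak a_1$. So $W$ preserves the $\rho$-shifted highest weight up to a character of $\mathfrak a_0$.

The canonical map from a Verma module to its contragredient factors as
\begin{equation}\label{three}
M_{\mathfrak a}\longrightarrow W(M_{\mathfrak a_0})\longrightarrow W(M_{\mathfrak a_0}^\vee)\longrightarrow M_{\mathfrak a}^\vee .
\end{equation}
In each degree all three determinants are polynomials in the highest weight and $k$. The image of the middle map is $W(L_{\mathfrak a_0})$.

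Translate the highest weight by $t\zeta$, where $\zeta=\str_{V'}$. For $X\in\mathfrak a_{-1}$ this adds $t\,\zeta([q(z),X])z^{-1}$ to $X(z)$, and the pairing $\zeta([\cdot,\cdot])$ between $\mathfrak a_1$ and $\mathfrak a_{-1}$ is non-degenerate. The other root vectors do not change. Order a PBW monomial with the modes of $\mathfrak a_{-1}$ on the left and those of $\mathfrak a_0$ on the right, and divide it by $t$ once for each mode of $\mathfrak a_{-1}$. As $t\to\infty$, its image under the first map tends to the corresponding monomial in $q,b,J$ plus terms whose Fock component has lower weight.

Hence the determinant of the first map, as a polynomial in $t$, has a non-zero constant leading coefficient. The same argument, applied to the raising operators acting on the highest covector, proves this for the third map. So the outer determinants have no non-constant factor invariant under translation by $\zeta$.

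Now start from $\mathfrak a=\mathfrak{gl}(V)$ and split the spaces until $\bigoplus\mathfrak{gl}(V_j)$ is reached. By (\ref{three}) and induction, every determinant that occurs in a degree $\nu'\le\nu$ divides the Shapovalov determinant of $\hgl(V)$ in that degree. The outer ones are therefore products of factors $\omega_\lambda(\gamma)$, where $\gamma\le\nu$ is a multiple of a root and $(\zeta,\gamma)\neq0$. By assumption these do not vanish at $\lambda$. Thus at each step $L_{\mathfrak a}$ and $W(L_{\mathfrak a_0})$ agree in all degrees $\le\nu$.
\end{proof}

We need $N_V$ in two cases. The first is $V=\mathbb C^{1|1}$ with equal coordinates. At $k=0$ the form (\ref{level}) is $\str X\str Y$. It vanishes on the ideal $\mathfrak{sl}(1|1)$, as does the highest weight, and it is non-degenerate on the quotient. So $L(\lambda)$ is the Fock module of one boson, and
\begin{equation}\label{oneone}
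N_{\mathbb C^{1|1}}(\lambda)=\varphi/\Theta(e^{-\beta}),
\end{equation}
where $\beta$ is the positive root of $\mathfrak{gl}(1|1)$. Let
$$
\psi=1+x+3x^2+\cdots
$$
be the coefficient of $y^0$ in $1/\Theta(y)$, expanded in powers of $y$ and $x/y$.

The second case is a purely even or purely odd $V$ with $\lambda$ antidominant, that is, $s_i(\lambda_i-\lambda_j)\notin\mathbb Z_{>0}$ for $i<j$. Here we use Arakawa's theorem \cite[Sections 7.6, 7.7]{Ar}, \cite{Ar2}. \emph{For a simple Lie algebra and any level, the ``$-$'' Drinfeld--Sokolov reduction is exact on the category $\mathcal O$. It takes Verma modules to Verma modules over the $W$-algebra, and it takes $L(\lambda)$ to an irreducible highest weight module if the finite part of $\lambda$ is antidominant.} At the critical level the $W$-algebra is commutative \cite{Fr}, so this irreducible module is one-dimensional. The Verma modules have graded dimension $\varphi^{-\mathrm{rank}}$. Including the centre of $\mathfrak{gl}(V)$ we get
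\begin{equation}\label{core}
N_V(\lambda)\big|_{e^{\varepsilon_i}=1}=\varphi^{\dim V}.
\end{equation}

We return to $\hsl(m|n)$. Modulo $\delta$, an arrow either exchanges two coordinates of the same parity with a non-zero integer difference, or adds an integer to two equal coordinates of opposite parity. All such moves occur.

Given $\lambda\in E$, choose a maximal family of disjoint pairs of equal coordinates of opposite parity, and let $r$ be the number of pairs. The remaining coordinates form the \emph{core}. By the two kinds of moves we can find, for every $d$, a weight $\kappa\in E$ with the same $r$ pairs such that

$1)$ the value of each pair differs from every other coordinate by more than $d$ in absolute value;

$2)$ the even and odd parts of the core are antidominant and have no common value.

\noindent We call such a weight \emph{$d$-separated}. Let $O(\kappa)$ be its orbit under the group generated by the reflections in the even roots $\varepsilon_i-\varepsilon_j$ of the core with $\kappa_i-\kappa_j\in\mathbb Z$.

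\begin{thm}\label{main}
Let $m\neq n$ and let $E$ be any class of critical weights of $\hsl(m|n)$. The irreducible characters in $E$ are given by (\ref{formula}), where $g_E$ is determined by the congruences
\begin{equation}\label{norm}
g_E(x)\sum_{j\ge0}x^j\sum_{\mu\in O(\kappa)}P_{\kappa,\mu-j\delta}(1)\ \equiv\ \varphi^{\,m+n-r-1}\,\psi^{\,r}\pmod{x^{d+1}} .
\end{equation}
Here $d\ge1$ is arbitrary and $\kappa\in E$ is any $d$-separated weight.
\end{thm}

\begin{proof}
Decompose $V$ into the $r$ spaces $\mathbb C^{1|1}$ and the even and odd parts of the core. We check the hypothesis of Proposition \ref{levi} for $\nu=d\delta$. Let $\gamma$ be $h$ times a positive root $\varepsilon_i-\varepsilon_j+l\delta$ joining two summands, with $\gamma\le d\delta$. Since $\delta$ is the sum of the simple roots, $h\le d$. The equation $\omega_\kappa(\gamma)=0$ means $\kappa_i-\kappa_j=\pm h$ for an even root and $\kappa_i=\kappa_j$ for an odd one. Both are excluded by $1)$ and $2)$.

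So in degrees $\le d\delta$ the ratio $\ch L(\kappa)/\ch M(\kappa)$ for $\hsl(m|n)$ is the product of $\varphi^{-1}$, of $r$ series (\ref{oneone}) and of the two series for the core. By (\ref{formula}), the left side of (\ref{norm}) is the sum of the coefficients of this ratio at $e^{\mu-\kappa}x^j$, $\mu\in O(\kappa)$, multiplied by $x^j$. By antidominance $\mu\ge\kappa$, so for $j\le d$ these terms have degree $\le d\delta$.

The roots of the pairs are linearly independent of each other and of the roots of the core. Our sum therefore takes the constant term $\varphi\psi$ from each series (\ref{oneone}). By (\ref{sum}) it takes all the terms of the series for the core, and by (\ref{core}) these contribute $\varphi^{m+n-2r}$. The product is $\varphi^{m+n-r-1}\psi^r$. Finally, the double sum in (\ref{norm}) has constant term $1$, so the congruence determines $g_E$ modulo $x^{d+1}$.
\end{proof}

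The remaining case $m=n$ reduces to this one.

\begin{corollary}\label{nn}
Let $\lambda$ be a critical weight of $\hgl(n|n)$. Append an even coordinate which is not congruent modulo $\mathbb Z$ to any $\lambda_i$, and let $\lambda'$ be the resulting critical weight of $\hsl(n+1|n)$. Then
$$
\ch L(\lambda)/\ch M(\lambda)=\ch L(\lambda')/\ch M(\lambda').
$$
\end{corollary}

\begin{proof}
Proposition \ref{levi} applies to $\mathbb C^{n|n}\oplus\mathbb C$ for every $\nu$, and $N_{\mathbb C}=\varphi$. Dividing by $\varphi$ we pass from $\hgl(n+1|n)$ to $\hsl(n+1|n)$.
\end{proof}

\section{Concluding remarks}

Theorem \ref{main} and Corollary \ref{nn} give all the critical characters of $\hgl(m|n)$, including that of the simple vacuum module. The series $g_E$ is the only part of the answer which is not read off from the graph of the class.

For the orthosymplectic, exceptional and twisted algebras we have not found $g_E$ outside the situation of Corollary \ref{trivial}. By Theorem \ref{relative} it remains to compute one character in each class. The argument of Section 5 would need an analogue of (\ref{core}) for typical weights of these superalgebras.

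By Theorem \ref{factor}, a suitable scalar multiple of $P(-v)$ has non-negative integer coefficients, since these are dimensions of stalks. For Lie algebras one expects $P$ to be expressed through Lusztig's periodic polynomials (see \cite{AF}). We have not made this comparison.

\end{document}
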